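\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{qu}{Question}
\newcommand{\In}{\mathrm{In}}
\newcommand{\CC}{\mathcal{C}}

\title{On mixed linear layouts with a fixed vertex order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mixed linear layout partitions the edges of an ordered graph into $s$ stacks, in which no two edges cross, and $q$ queues, in which no two edges nest. Deciding whether such a layout exists is NP-complete for $s\ge4$ and polynomial when $s=0$ or $s+q\le2$. We settle all remaining cases by giving an $n^{O(q^2+1)}$ time algorithm for $s\le3$. Hence, unless P$=$NP, the problem for fixed $s$ and $q$ is polynomial exactly when $s\le3$, however many queues there are. The algorithm applies the constant-size neighbourhood representatives of Belmonte and Vatshelle to a decomposition that depends on the unknown layout.

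We also show that $q$ has to be fixed. When it is part of the input the problem is NP-complete for every $s\ge1$. In particular it is NP-complete to decide whether a permutation splits into one decreasing and $q$ increasing subsequences.
\end{abstract}

\section{Introduction}

Stacks and queues are the two simplest ways to store items between their arrival and their departure. Suppose the timetable is given and we must assign each item to one of $s$ stacks or $q$ queues. Draw each item as an edge from its arrival time to its departure time. Two items can share a stack if their edges do not cross, and they can share a queue if their edges do not nest. The question goes back to the work of Even and Itai \cite{EI71} and Tarjan \cite{Tarjan72} on sorting. In graph drawing such an assignment is called a mixed linear layout \cite{HR92}. We study the following problem.

\begin{quote}
\textsc{$(s,q)$-Layout}: given a graph and a linear order of its vertices, can the edges be partitioned into $s$ stacks and $q$ queues?
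\end{quote}

With queues alone the problem is polynomial \cite{HR92}. With stacks alone it is $s$-colouring of circle graphs, which is easy for $s\le2$ and NP-complete for $s\ge4$ \cite{Unger88}. De Col, Klute and N\"ollenburg \cite{CKN19} showed that the hardness survives the addition of queues. The case $s=q=1$ is an instance of 2-SAT. To our knowledge no polynomial algorithm has been published for any pair with $1\le s\le3$ and $s+q\ge3$, not even for one stack and two queues or for two stacks and one queue.

Two special cases have received much attention. The first is that of a matching in which all left endpoints precede all right endpoints. Here we are asked to split a permutation into $s$ decreasing and $q$ increasing subsequences. This is polynomial for fixed $s$ and $q$ \cite{BK86}, even fixed parameter tractable \cite{HKLRS13}, and NP-complete when both numbers belong to the input \cite{Wagner84}. The second is $(s,q)=(3,0)$. A polynomial algorithm claimed in \cite{Unger92} was shown to be flawed \cite{BRS24}, and the case is listed as unsolved in \cite{DW04,DFR26}. E~S, Ganian, Lokshtanov and Surianarayanan \cite{EGLS25} solve it in time $n^{O(\log n)}$, and quasi-polynomial time has since been reached for a larger class of ordered graphs \cite{BDPRZ26}. These algorithms do not handle queues.

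We complete the classification (see Table~\ref{tab}). For $s\le3$ we solve \textsc{$(s,q)$-Layout} in time $n^{O(q^2+1)}$ (Theorem~\ref{main}). For every $s\ge1$ we show that the problem is NP-complete when $q$ is part of the input (Theorem~\ref{hardq}).

\begin{table}[h]
\centering
\begin{tabular}{l|cccc}
 & $q=0$ & $q=1$ & fixed $q\ge2$ & $q$ in the input\\ \hline
$s=0$ & P & P & P & P\\
$s=1$ & P & P & \textbf{P} & \textbf{NP-complete}\\
$s=2$ & P & \textbf{P} & \textbf{P} & \textbf{NP-complete}\\
$s=3$ & \textbf{P} & \textbf{P} & \textbf{P} & \textbf{NP-complete}\\
$s\ge4$ & NP-complete & NP-complete & NP-complete & NP-complete
\end{tabular}
\caption{The complexity of \textsc{$(s,q)$-Layout}. Bold entries are proved in this paper.}
\label{tab}
\end{table}

Our starting point is an idea of Belmonte and Vatshelle \cite{BV10}. They decompose permutation graphs, among other classes, so that the neighbourhood of any vertex set across a cut is already the neighbourhood of a constant number of its members. There are then only polynomially many neighbourhoods, and the dynamic programming of \cite{BTV09} runs in polynomial time. Nesting defines a permutation graph on the edges, so this idea suits queues. Crossing defines a circle graph, and they point out that for circle graphs no such decomposition can be found in polynomial time unless P$=$NP.

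We therefore let the stacks choose the decomposition, and we make sure that every choice they can make is good for the queues. The stacks choose arcs of a circle by the halving procedure of \cite{EGLS25}. We run that procedure on the whole graph rather than on subinstances, which gives one polynomial family of arcs. We then keep the number of arcs bounding a subproblem constant by balancing its boundary, as in the approximation of tree-width \cite{RS95}. An arc does not separate the queue constraints, since an edge outside it may nest with any number of edges inside. The representatives take care of this. Finally, we must know which of the edges leaving an arc lie in queues. For this we adapt the sparse--dense partitions of Feder, Hell, Klein and Motwani \cite{FHKM03}, together with iterative compression \cite{RSV04}.

\section{Framework}

Throughout the paper $G$ has vertices $1,\dots,n$ and a set $E$ of $m$ edges. An edge is written $(l,r)$ with $l<r$.

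\begin{defi}
Two edges $(l,r)$ and $(l',r')$ with $l<l'$ \emph{cross} if $l'<r<r'$, and they \emph{nest} if $r'<r$. An \emph{$(s,q)$-layout} of $S\subseteq E$ assigns each edge of $S$ to one of $s$ stacks or $q$ queues, so that no two edges of a stack cross and no two edges of a queue nest. A \emph{rainbow} is a set of pairwise nesting edges, and a \emph{twist} is a set of pairwise crossing edges.
\end{defi}

Edges with a common endpoint neither cross nor nest. When $s$ and $q$ are clear we simply say layout.

\begin{lem}[\cite{HR92}]\label{rainbow}
A set of edges can be partitioned into $q$ queues if and only if it contains no rainbow of size $q+1$.
\end{lem}

For crossings it is convenient to make all endpoints distinct. Replace each vertex $v$ by one \emph{point} for each incident edge. First come the edges ending at $v$, by decreasing left endpoint. Then come the edges starting at $v$, by decreasing right endpoint. We obtain a sequence of $2m$ points, in which every edge has a first and a second point. Two edges cross if and only if their points alternate. Nesting will always refer to the original vertices.

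\begin{defi}
An \emph{arc} is a nonempty proper subset $A$ of the points that is consecutive in the cyclic order. Its complement is the arc $\overline A$. We write $\In(A)$ for the set of edges with both points in $A$, and $X(A)=X(\overline A)$ for the set of edges with exactly one point in $A$.
\end{defi}

An edge of $\In(A)$ never crosses an edge of $\In(\overline A)$. For nesting we use the neighbourhood equivalence of \cite{BTV09,BV10}. For $Y\subseteq E$ let $N(Y)$ be the set of edges that nest with some edge of $Y$.

\begin{defi}
Let $\mu$ assign the edges of $S\subseteq E$ to stacks and queues, and let $Y_j$ be the set of edges it assigns to queue $j$. The \emph{signature} of $\mu$ is $(N(Y_1)\setminus S,\dots,N(Y_q)\setminus S)$.
\end{defi}

\begin{defi}
A layout $\lambda$ of $E$ is \emph{saturated} if every edge on a stack nests with some edge of each queue. The \emph{outline} of $\lambda$ is the map $c:E\to\{0,\dots,s\}$, where $c(e)=i$ if $e$ is on stack $i$ and $c(e)=0$ if $e$ is in a queue.
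\end{defi}

Every layout can be made saturated by moving edges from stacks to queues for as long as possible.

\section{Upper Bounds on the Number of States}\label{upper}

In this section $1\le s\le3$, and we assume that an $(s,q+1)$-layout $\lambda_0$ of $E$ is given. We call it the \emph{reference layout}. Section~\ref{algo} explains how to obtain it.

\subsection{Signatures}

\begin{defi}
A \emph{box} is a set $\{(l,r)\in E: l\in I,\ r\in J\}$, where $I$ and $J$ are intervals of integers.
\end{defi}

The next lemma is a two-dimensional form of the argument for permutation graphs in \cite{BV10}.

\begin{lem}\label{rep}
Let $S$ be a union of $t$ boxes. Every $Y\subseteq S$ has a subset $Y'$ of size at most $4t$ with $N(Y')\setminus S=N(Y)\setminus S$.
\end{lem}

\begin{proof}
For each box $B$ that meets $Y$, put into $Y'$ four edges of $Y\cap B$, having respectively the smallest and the largest left endpoint and the smallest and the largest right endpoint.

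Let $f=(l,r)\notin S$ nest with $e\in Y\cap B$, where $B$ is given by $I$ and $J$. Since $f\notin B$, we have $l\notin I$ or $r\notin J$. If $l$ is to the left of $I$, then $e$ lies inside $f$, and so does the chosen edge with the smallest right endpoint. If $l$ is to the right of $I$, then $f$ lies inside $e$, and hence inside the chosen edge with the largest right endpoint. The case $r\notin J$ is symmetric, using left endpoints.
\end{proof}

Call $S\subseteq E$ \emph{simple} if the sequence of points can be cut into at most $36$ intervals so that membership of an edge in $S$ depends only on which intervals contain its two points.

\begin{cor}\label{sig}
The layouts of a simple set have $n^{O(q)}$ distinct signatures.
\end{cor}

\begin{proof}
Consider an interval of points that begins at vertex $u$ and ends at vertex $v$. The edges whose first point lies in it form at most three boxes: one with left endpoint $u$, one with left endpoint $v$, and one with left endpoints strictly between. The same holds for second points. An intersection of boxes is a box, so a simple set is a union of at most $t=9\cdot36^2$ boxes. By Lemma~\ref{rep} each entry of a signature takes at most $(m+1)^{4t}$ values.
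\end{proof}

\subsection{Queue edges leaving an arc}

\begin{defi}
A \emph{fan} is the set of all edges with a given left endpoint, or the set of all edges with a given right endpoint.
\end{defi}

\begin{thm}\label{splits}
For every arc $A$ we can compute in time $n^{O(q^2+1)}$ a family $\mathcal Q(A)$ of subsets of $X(A)$ with the following property. If $Q$ is the set of queue edges of a saturated $(s,q)$-layout of $E$, then $Q\cap X(A)\in\mathcal Q(A)$.
\end{thm}

\begin{proof}
Let $\lambda$ be such a layout, and let $Q_0$ be the set of queue edges of $\lambda_0$. We first show that $Q$ and $Q_0$ agree on $X(A)$ outside a few fans.

Replacing $A$ by $\overline A$ if necessary, $A$ is an interval of the sequence of points, say from vertex $u$ to vertex $v$. An edge of $X(A)$ lies in one of the four fans at $u$ and $v$, or in one of the sets
\[
X^-=\{(l,r)\in E: l<u<r<v\},\qquad X^+=\{(l,r)\in E: u<l<v<r\}.
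\]
Two edges of $X^-$ without a common endpoint either cross or nest. So the edges of $X^-$ that lie both on a given stack of one layout and in a given queue of the other pairwise share an endpoint. In $X^-$ every left endpoint precedes every right endpoint, so these edges lie in one fan. The same holds for $X^+$. Every edge on which $Q$ and $Q_0$ differ lies on a stack of one layout and in a queue of the other, and there are $s(q+1)+sq$ such pairs. Hence $Q$ and $Q_0$ agree on $X(A)$ outside at most $4+2s(2q+1)\le12q+10$ fans.

We next describe $Q$ on the fan with left endpoint $w$. Let $a_j$ be the largest right endpoint of an edge of queue $j$ of $\lambda$ that starts before $w$, or $0$ if there is none. Let $b_j$ be the smallest right endpoint of an edge of that queue that starts after $w$, or $n+1$ if there is none. The edge $(w,r)$ nests with no edge of queue $j$ if and only if $a_j\le r\le b_j$. Since $\lambda$ is saturated, $(w,r)\in Q$ if and only if $r$ lies in one of the $q$ intervals $[a_j,b_j]$. Fans with a given right endpoint are symmetric.

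Thus $Q\cap X(A)$ is determined by $\lambda_0$, at most $12q+10$ fans, and $q$ intervals for each fan. We enumerate all such choices.
\end{proof}

\subsection{Stack edges leaving an arc}

The following observation and the halving in the next proof are from \cite{EGLS25}. This is the only place where the bound of three stacks is essential.

\begin{lem}\label{four}
Let $I_1,I_2,I_3,I_4$ be disjoint arcs in this cyclic order. In every layout with at most three stacks, the edges between $I_1$ and $I_3$ use at most one stack, or the edges between $I_2$ and $I_4$ use at most one stack.
\end{lem}

\begin{proof}
Each edge of the first set crosses each edge of the second, so the two sets use disjoint sets of stacks.
\end{proof}

\begin{defi}
A \emph{labelled arc} is a pair $(A,\gamma)$, where $A$ is an arc and $\gamma:X(A)\to\{0,\dots,s\}$. It is \emph{correct} for a layout $\lambda$ if $\gamma$ is the restriction of the outline of $\lambda$ to $X(A)$.
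\end{defi}

\begin{thm}\label{arcs}
We can compute in time $n^{O(q^2+1)}$ a family $\CC$ of labelled arcs, closed under replacing $(A,\gamma)$ by $(\overline A,\gamma)$, with the following property. For every saturated $(s,q)$-layout $\lambda$ of $E$ and every partition of the points into four arcs, some $(A,\gamma)\in\CC$ is correct for $\lambda$, and each of $A$ and $\overline A$ contains one of the four arcs.
\end{thm}

\begin{proof}
We use a branching procedure. It maintains a partition of the points into arcs $L,T,R,B$, in this cyclic order, and a proposed stack for each edge between $L$ and $R$.

It starts with any such partition, and proposes one stack for all edges between $L$ and $R$. While $|T|\ge2$, it splits $T$ into halves $T_1$ and $T_2$, with $T_1$ next to $L$, and does one of two things:
\begin{enumerate}
\item it proposes one stack for all edges between $L$ and $T_2$, and moves $T_2$ into $R$;
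\item it proposes one stack for all edges between $T_1$ and $R$, and moves $T_1$ into $L$.
\end{enumerate}
It treats $B$ in the same way. When $T$ and $B$ are single points, it proposes a stack for each edge joining one of these two points to $R$, and sets $A=\overline R$. Every edge of $X(A)$ now has a proposed stack. Finally it picks a set in $\mathcal Q(A)$, gives its edges the label $0$, and labels the other edges of $X(A)$ with their proposed stacks. We put $(A,\gamma)$ and $(\overline A,\gamma)$ into $\CC$.

There are $O(m^4)$ ways to start, and at most $2\lceil\log_2 2m\rceil$ halving steps with at most six options each. With Theorem~\ref{splits} this gives the running time.

Now fix $\lambda$ and four arcs. We follow a branch in which every proposal for a stack edge of $\lambda$ is right. By Lemma~\ref{four} we can start such a branch with two opposite arcs as $L$ and $R$. The same lemma, applied to $L,T_1,T_2,R$, shows that each halving step has an option that continues it, and likewise for $B$. The last two proposals are unconstrained. By Theorem~\ref{splits} we can then pick exactly the queue edges of $\lambda$ in $X(A)$, so $(A,\gamma)$ is correct. Since $L$ and $R$ only grow, $A$ contains the initial $L$ and $\overline A$ contains the initial $R$.
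\end{proof}

\subsection{Frames}

\begin{defi}
A \emph{frame} is a set $F\subseteq\CC$ of at most $16$ labelled arcs. Its \emph{part} $P(F)$ is the set of edges having no point in any arc of $F$. Stack $i$ is \emph{forbidden} at $e\in P(F)$ if for some $(A,\gamma)\in F$ an edge $f\in X(A)$ with $\gamma(f)=i$ crosses $e$. An \emph{$F$-layout} is an $(s,q)$-layout of $P(F)$ that puts no edge on a stack forbidden at it.
\end{defi}

There are $n^{O(q^2+1)}$ frames. Fix a saturated $(s,q)$-layout $\lambda$ of $E$, and call a frame \emph{correct} if all its labelled arcs are correct for $\lambda$. The next lemma says that correct frames with the same part impose the same constraints. This allows us to discard arcs.

\begin{lem}\label{forb}
Let $F$ be correct and $e\in P(F)$. Stack $i$ is forbidden at $e$ if and only if $\lambda$ puts on stack $i$ some edge outside $P(F)$ that crosses $e$.
\end{lem}

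\begin{proof}
For each arc $A$ of $F$ the set $X(A)$ is disjoint from $P(F)$, which gives one direction. Conversely, let $f\notin P(F)$ cross $e$. Then $f$ has a point in some arc $A$ of $F$. As $e\in\In(\overline A)$, we have $f\notin\In(A)$. Hence $f\in X(A)$, and its label is correct.
\end{proof}

\begin{thm}\label{split}
Let $P$ be the part of a correct frame, with $|P|\ge2$. There is a correct $(A,\gamma)\in\CC$ such that $P\cap\In(A)$ and $P\cap\In(\overline A)$ are proper subsets of $P$, and both are parts of correct frames.
\end{thm}

\begin{proof}
Let $F$ be a smallest correct frame with part $P$. For any $(A,\gamma)\in\CC$, adding $(\overline A,\gamma)$ to $F$ leaves the edges $P\cap\In(A)$, and adding $(A,\gamma)$ leaves the edges $P\cap\In(\overline A)$.

Suppose $|F|\le15$. Partition the points into four arcs, each containing a point of an edge of $P$, and apply Theorem~\ref{arcs}. Each of $A$ and $\overline A$ contains a point of an edge of $P$, so both subsets are proper. Both enlarged frames are correct and have at most $16$ arcs.

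Suppose $|F|=16$. By minimality each arc of $F$ has a point lying in no other arc of $F$. Let $z_1,\dots,z_{16}$ be such points in cyclic order, and let $O_i$ be the arc of $F$ containing $z_i$. Then $O_i$ lies strictly between $z_{i-1}$ and $z_{i+1}$. Partition the points into four arcs $I_1,\dots,I_4$, where $I_h$ contains $z_{4h-3},\dots,z_{4h}$. Then $I_h$ contains $O_{4h-2}$ and $O_{4h-1}$.

Apply Theorem~\ref{arcs} to this partition. Each of $A$ and $\overline A$ contains two arcs of $F$. After adding $A$, or $\overline A$, we can delete these two arcs without changing the union of the arcs. So both subsets are parts of correct frames with at most $15$ arcs. By the choice of $F$, neither equals $P$.
\end{proof}

\section{Lower Bounds}

We now show that neither restriction in our algorithm can be dropped. Membership in NP is clear for all problems in this section. The first result is known, and we recall the short argument.

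\begin{thm}[\cite{Unger88,CKN19}]\label{hards}
For all fixed $s\ge4$ and $q\ge0$, \textsc{$(s,q)$-Layout} is NP-complete.
\end{thm}

\begin{proof}
The case $q=0$ is due to Unger. Given an instance $G$ of that case, surround it by $q$ twists of size $s+1$, nested inside one another. Each twist has an edge in a queue. These $q$ edges occupy all the queues and nest with every edge of $G$, so $G$ must be laid out on the stacks. Conversely, each twist fits into one queue.
\end{proof}

A \emph{separated matching} is an ordered matching in which every left endpoint precedes every right endpoint. Two of its edges cross if their left endpoints and their right endpoints come in the same order, and they nest otherwise. Separated matchings correspond to permutations, with stacks as decreasing and queues as increasing subsequences.

\begin{thm}\label{hardq}
For every fixed $s\ge1$ it is NP-complete to decide, given a separated matching and an integer $q$, whether it has an $(s,q)$-layout.
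\end{thm}

\begin{proof}
Let first $s=1$. We reduce from the following NP-complete problem \cite{Lovasz73}: given triples $C_1,\dots,C_b\subseteq\{1,\dots,a\}$, colour the elements red and blue so that every triple has both colours.

Every edge we create has a \emph{time} $t$ and an \emph{offset} $o$. Number the edges arbitrarily. Order the left endpoints by increasing $t-o$, and after them the right endpoints by decreasing $t+o$. On both sides break ties by increasing number. If the times of two edges differ by $\Delta t$ and their offsets by $\Delta o$, in absolute value, then:
\begin{itemize}
\item they nest if $\Delta t>\Delta o$;
\item they cross if $\Delta t<\Delta o$ or $\Delta t=\Delta o=0$;
\item if they nest, then $\Delta t\ge\Delta o$ and the inner edge has the strictly later time.
\end{itemize}

Put $M=100b(a+1)$ and $q=M+2$. The triple $C_j$ gets a \emph{positive track}, with offset $10(b+j)$, and a \emph{negative track}, with offset $-10(b+j)$. On every track we create two \emph{filler} edges at each time $1,\dots,M$. On both tracks of $C_j$ we also create, for each $i\in C_j$, a \emph{literal} edge of element $i$ at time $100bi+20j+\frac12$.

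Consider two literal edges. If they belong to different elements, then $\Delta t>80b$ and $\Delta o\le40b$, so they nest. If they belong to the same element and to tracks of the same sign, then $\Delta t=2\Delta o>0$, so they nest. If they belong to the same element and to tracks of opposite signs, then $\Delta t<20b<\Delta o$, so they cross.

Suppose there is a $(1,q)$-layout. The two fillers with the same time and track cross, so at least one of them is in a queue. These $M$ queue edges of a track and its three literal edges form a rainbow of size $q+1$. So every track has a literal edge on the stack. Colour an element red if one of its positive literal edges is on the stack, and blue otherwise. An element with a negative literal edge on the stack is then blue. Hence every triple has both colours.

Conversely, given such a colouring, put on the stack the positive literal edges of red elements and the negative literal edges of blue elements. No two of them cross, and each track keeps at most two literal edges. List a rainbow of the remaining edges from the outside in, and suppose it changes track $k$ times. The times increase strictly. At each change they increase by at least $10$, so at least nine integer times are skipped. The rainbow therefore has at most $M-9k$ fillers and at most $2(k+1)$ literal edges, which makes at most $q$ edges. Lemma~\ref{rainbow} gives the queues.

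For $s>1$, add $s-1$ rainbows of size $q+1$. Place their left endpoints after all old left endpoints and their right endpoints after all old right endpoints, with the rainbows in the same order on both sides. Each new edge crosses every edge outside its own rainbow. Each new rainbow needs a stack, fits on one stack, and shares that stack with no other edge. This leaves one stack for the original instance.
\end{proof}

\section{Page partitioning}\label{algo}

We now combine the bounds of Section~\ref{upper}. As in \cite{BTV09}, partial solutions with the same neighbourhoods are interchangeable.

\begin{lem}\label{union}
Let $\lambda$ be a layout of $E$, and let $S_1,S_2\subseteq E$ be disjoint. For $i=1,2$ let $\mu_i$ be a layout of $S_i$ with the same signature as $\lambda|_{S_i}$. Then no two edges in one queue of $\mu_1\cup\mu_2$ nest, and $\mu_1\cup\mu_2$ has the same signature as $\lambda|_{S_1\cup S_2}$.
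\end{lem}

\begin{proof}
Fix a queue, and let $Y_i$ and $Y_i^*$ be its edges in $\mu_i$ and in $\lambda|_{S_i}$. Suppose $e_2\in Y_2$ nests with an edge of $Y_1$. Since $N(Y_1)\setminus S_1=N(Y_1^*)\setminus S_1$, it nests with some $e_1\in Y_1^*$. Then $e_1\in N(Y_2)\setminus S_2=N(Y_2^*)\setminus S_2$. So two edges in one queue of $\lambda$ nest, a contradiction. The second claim follows from $N(Y_1\cup Y_2)=N(Y_1)\cup N(Y_2)$.
\end{proof}

\begin{thm}\label{main}
For $s\le3$ and every $q$, we can in time $n^{O(q^2+1)}$ either find an $(s,q)$-layout of an ordered graph on $n$ vertices or conclude that it has none.
\end{thm}

\begin{proof}
The case $s=0$ is in \cite{HR92}, so let $s\ge1$. We insert the edges one at a time. If at some stage there is no layout, then $G$ has none. Otherwise the layout found at the previous stage, together with an extra queue holding the new edge, is a reference layout for the current stage. It therefore suffices to solve the problem when a reference layout is given.

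\medskip\noindent\emph{The algorithm.}
To \emph{reduce} a set of assignments with a common domain means to discard those that are not layouts, and then to keep one for each signature. Compute $\CC$. For each frame $F$, in order of increasing $|P(F)|$, we compute a reduced set $\mathrm{Tab}(F)$ of $F$-layouts. Write $P=P(F)$. If $|P|\le1$, we list all $F$-layouts and reduce.

Otherwise we perform one \emph{run} for each $(A,\gamma)\in\CC$ and each pair of frames $F_1,F_2$ such that
\[
P(F_1)=P\cap\In(A)\ne P\qquad\text{and}\qquad P(F_2)=P\cap\In(\overline A)\ne P.
\]
A run has two steps.
\begin{enumerate}
\item Form all unions $\mu_1\cup\mu_2$ with $\mu_i\in\mathrm{Tab}(F_i)$, and reduce.
\item Go through the edges $e$ of $Z=P\cap X(A)$ in the order of their first points. If $\gamma(e)\ne0$, extend every current layout by putting $e$ on stack $\gamma(e)$. If $\gamma(e)=0$, extend it in all $q$ ways of putting $e$ in a queue. Reduce after each edge.
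\end{enumerate}
We collect the results of all runs, keep those that are $F$-layouts, and reduce. This is $\mathrm{Tab}(F)$. The empty frame has part $E$. We output a member of $\mathrm{Tab}(\emptyset)$ if there is one, and otherwise report that there is no layout.

\medskip\noindent\emph{Running time.}
Every domain that occurs is either the part of a frame, or such a part with a final segment of $Z$ removed. Membership in it is decided by at most $17$ arcs and one threshold on the first point. These cut the sequence of points into at most $36$ intervals, so the domain is simple. By Corollary~\ref{sig} every reduced set has size $n^{O(q)}$. There are $n^{O(q^2+1)}$ frames and runs, which gives the bound.

\medskip\noindent\emph{Correctness.}
Whatever is output has been checked to be a layout. Conversely, suppose $E$ has a layout, and fix a saturated one $\lambda$. We prove by induction on $|P(F)|$ that, for every correct frame $F$, some member of $\mathrm{Tab}(F)$ has the signature of $\lambda|_{P(F)}$. The empty frame is correct, so this proves the theorem.

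By Lemma~\ref{forb}, $\lambda|_{P(F)}$ is an $F$-layout. This settles the case $|P(F)|\le1$. Otherwise Theorem~\ref{split} provides a run in which $(A,\gamma)$, $F_1$ and $F_2$ are all correct. We consider this run.

No assignment formed in it has a conflict on a stack, either within its domain or with the edges that $\lambda$ places outside its domain. Indeed, edges of $P(F_1)$ do not cross edges of $P(F_2)$. An edge of $Z$ is put on a stack only if $\lambda$ puts it on that stack. By Lemma~\ref{forb}, every member of $\mathrm{Tab}(F_i)$ avoids all stack conflicts with $\lambda$ outside $P(F_i)$. In particular, by the same lemma, every layout that survives the run is an $F$-layout.

By induction and Lemma~\ref{union}, after step 1 some current layout has the signature of $\lambda$ restricted to the current domain. This remains true throughout step 2. Since $\gamma$ is correct, one of the extensions tried puts $e$ where $\lambda$ puts it. Lemma~\ref{union} applies to this extension with $S_2=\{e\}$, and reducing retains a layout with the same signature. The run thus ends with an $F$-layout having the signature of $\lambda|_P$, and the final reduction retains one as well.
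\end{proof}

The \emph{mixed page number} of an ordered graph is the least value of $s+q$ for which it has an $(s,q)$-layout.

\begin{cor}
Deciding whether an ordered graph has mixed page number at most $k$ is polynomial for $k\le3$ and NP-complete for every fixed $k\ge4$.
\end{cor}

\begin{proof}
For $k\le3$, apply Theorem~\ref{main} to each pair with $s+q=k$. For $k\ge4$, take an instance of \textsc{$(k,0)$-Layout}. To its right place $k$ rainbows of size $k+1$, so that edges of different rainbows cross. With at most $k$ queues each rainbow needs a stack of its own, which forces $s=k$. The rainbows do fit on $k$ stacks, and they cross no old edge.
\end{proof}

In a parallel network \cite{EI71,Tarjan72}, each element of a permutation moves from the input into one stack or queue, and later from there to the output.

\begin{cor}
For fixed $s\le3$ and $q$, we can decide in polynomial time whether a permutation can be sorted by $s$ stacks and $q$ queues in parallel.
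\end{cor}

\begin{proof}
A schedule of the moves defines an ordered matching, and the valid assignments for that schedule are its layouts. Let $x$ precede $y$ in the input. If $x>y$, their edges nest in every schedule. If $x<y$, they never nest, and they cross exactly when $y$ is read before $x$ is output. Consider the schedule that outputs every element as early as possible. Each of its crossings occurs in every other schedule. So it suffices to apply Theorem~\ref{main} to its matching.
\end{proof}

\section{Conclusion}

We have determined the complexity of \textsc{$(s,q)$-Layout} for every pair $(s,q)$. The boundary lies between three and four stacks, and a fixed number of queues does not move it. The reason is that the queues need no decomposition of their own. Every part that the stacks can produce is a union of a constant number of boxes, so its nesting neighbourhoods have representatives of constant size.

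Theorem~\ref{hardq} rules out a running time polynomial in both $n$ and $q$, unless P$=$NP. It does not rule out fixed parameter tractability, which is known for separated matchings \cite{HKLRS13}.

\begin{qu}
For $1\le s\le3$, can \textsc{$(s,q)$-Layout} be solved in time $f(q)\,n^{O(1)}$?
\end{qu}

Our use of saturation requires that every edge is allowed in every queue.

\begin{qu}
Does the problem remain polynomial for fixed $s\le3$ and $q$ when each edge comes with a list of allowed stacks and queues?
\end{qu}

\end{document}
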